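\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\sH}{\mathsf H}
\newcommand{\sF}{\mathsf F}
\newcommand{\hq}{/\!\!/}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}
\title{The topology of the space of Heegaard surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the stable homology of the space of Heegaard surfaces in a compact oriented $3$-manifold $M$ with boundary. It is the homology of a space of maps from $M$ to $S^3$. When $M$ is a ball, this says that the stable Goeritz group has the homology of $\Omega^3_0S^3$. The method is the group completion argument that Tillmann applied to closed strings, in the form given to it by Baas, Cohen and Ram\'irez for surfaces with variable boundary data. No theorem of Madsen--Weiss type is available as an input here, and we identify the group completion by means of a stable, parametrized version of Haken's lemma.
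\end{abstract}

\section*{Introduction}

A Heegaard surface divides a $3$-manifold into two handlebodies. It can be stabilized by adding a small unknotted handle. Reidemeister and Singer \cite{Rei,Sin} proved that any two Heegaard surfaces in the same manifold become isotopic after stabilization, and Waldhausen \cite{Wal} proved that $S^3$ has only one in each genus. These are statements about the path components of the \emph{space} of Heegaard surfaces, whose homotopy groups were later related to mapping class groups by Johnson and McCullough \cite{JM}.

For the $3$-ball, the space of Heegaard surfaces of genus $g$ is the classifying space of the \emph{Goeritz group}
$$G_g\subset\Gamma_{g,1}.$$
This is the group of mapping classes of the standard surface, relative to its boundary circle, that extend over both handlebodies. Powell \cite{Pow} proposed generators for the Goeritz groups of $S^3$. Freedman and Scharlemann \cite{FS} showed that they suffice in genus three, and Scharlemann \cite{Sch} showed that they suffice after stabilization. To our knowledge the results on the stable space stop at $\pi_0$ and $\pi_1$, and its homology has not been determined for any $3$-manifold.

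For the full mapping class group the corresponding question has been answered. Tillmann \cite{Til} deduced from Harer stability and the generalized group completion theorem that $\Z\times B\Gamma_\infty$ has the homology of the loop space of a cobordism category. Madsen and Weiss \cite{MW} then obtained a homology equivalence
$$\Z\times B\Gamma_\infty\longrightarrow\Omega^\infty\mathbb{CP}^\infty_{-1}.$$
Baas, Cohen and Ram\'irez \cite{BCR} extended Tillmann's argument to surfaces with free boundary and windows. Their idea is to refine the boundary data until every gluing map becomes a homology isomorphism after stabilization, so that the moduli spaces are the fibers of a homology fibration. Cantero and Randal-Williams \cite{CRW} computed the stable homology of spaces of surfaces embedded in simply connected manifolds of dimension at least five. Their proof rests on general position, which is lost in codimension one.

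\medskip
Our aim is to carry the idea of \cite{BCR} over to Heegaard surfaces. The boundary data will be a system of curves $\gamma\subset\partial M$, the sutures, along which the surface meets $\partial M$. Small circles of $\gamma$ play the part of the windows. A closed manifold is treated by removing a ball and placing one suture on the new boundary sphere.

Some notation is needed for the main result. Let $\cH(M)$ be the space of Heegaard surfaces with boundary $\gamma$, of all genera. Let $\cH_\infty(M)$ be its mapping telescope under stabilization, and put $G_\infty=\varinjlim G_g$. If a surface is the regular zero set of a function $f$, then the $1$-jet $(f,df)$ never vanishes. Since $M$ is parallelizable, we obtain a map
$$j^1:\cH_\infty(M)\longrightarrow\Map_\partial(M,S^3)$$
to the space of maps with fixed boundary values.

\begin{theorem}\label{main}
\begin{enumerate}
\item The Heegaard surfaces in the ball form a monoid $\sH$, and $j^1$ induces a weak equivalence $B\sH\simeq\Omega^2S^3$.
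\item There is a homology equivalence
$$\Z\times BG_\infty\longrightarrow\Omega^3S^3.$$
\item Let $M$ be any compact connected oriented $3$-manifold, with nonempty sutures that meet every boundary component. Then
$$j^1:\cH_\infty(M)\longrightarrow\Map_\partial(M,S^3)$$
is a homology equivalence.
\end{enumerate}
\end{theorem}

Homology has integer coefficients unless others are shown. In degree zero, part 3 is the Reidemeister--Singer theorem. The theorem concerns the colimit over the genus, and we make no claim about a stable range.

\begin{corollary}\label{cor}
The group $G_\infty$ is rationally acyclic, and $H_1(G_\infty)\cong H_2(G_\infty)\cong\Z/2$. For each prime $p$, the first $p$-torsion in its homology is a copy of $\Z/p$ in degree $2p-3$.
\end{corollary}

Section 1 contains the definitions and the results that we quote. In Section 2 we show that three complexes of arcs become contractible after stabilization. Section 3 proves the analogue of Harer stability: the stable homology does not depend on the sutures. It follows that puncturing the ball creates no new difference between the two sides of $j^1$. In Section 4 we show that any difference for the ball would nevertheless create a new one for the punctured ball. This proves parts 1 and 2. Section 5 deduces part 3.

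\section{Heegaard surfaces and the monoid $\sH$}

We start with the surfaces themselves, in the sutured setting of \cite{Juh}.

\begin{definition}
A \emph{sutured manifold} is a compact connected oriented $3$-manifold $M$ with a nonempty closed $1$-manifold $\gamma\subset\partial M$ dividing $\partial M$ into subsurfaces $R_-$ and $R_+$, one on each side of every circle. It is \emph{full} if $\gamma$ meets every component of $\partial M$.

A \emph{compression body on} a surface $R$ is a connected manifold obtained from $R\times I$ by attaching $1$-handles to $R\times\{1\}$. A \emph{Heegaard surface} is a surface $\Sigma\subset M$ with boundary $\gamma$ that divides $M$ into compression bodies $U_-$ on $R_-$ and $U_+$ on $R_+$.
\end{definition}

Heegaard surfaces exist, they are connected, and $\pi_1\Sigma\to\pi_1M$ is onto. If $M$ is full then $U_\pm$ are handlebodies. We use freely the following standard fact. Cut a compression body along a disc whose boundary misses $R$ or meets $R$ in one arc. Then each piece is a compression body on its part of $R$, or a handlebody if that part is empty.

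A system of disjoint arcs $a_i\subset\Sigma$ with ends on $\gamma$ is \emph{primitive in} $U_\pm$ if there are disjoint discs $D_i\subset U_\pm$, with boundary in $\Sigma$, such that $D_i$ meets $a_i$ once and misses the other arcs. This holds exactly when $U_\pm$ is a compression body on the union of $R_\pm$ and a neighborhood of the arcs. To see this, cut along the $D_i$ and slide the feet of the resulting handles along the arcs to $\gamma$. Conversely, each band added to $R_\pm$ has a vertical disc over its cocore.

\begin{definition}
Fix a function $f_0$ near $\partial M$ which cuts out a collar on $\gamma$ transversally and has sign $\pm$ on $R_\pm$. Let $\cH(M)$ be the space of smooth functions that equal $f_0$ near $\partial M$, have $0$ as a regular value, and vanish on a Heegaard surface. Let $\cF(M)$ be the space of nowhere zero sections of $\R\oplus T^*M$ that equal $(f_0,df_0)$ near $\partial M$.
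\end{definition}

The functions defining a given surface form a convex set, so we do not distinguish them from the surface. We have $\cF(M)\simeq\Map_\partial(M,S^3)$ and the map $j^1:\cH(M)\to\cF(M)$. When the sutures vary we write $\cH(M,\gamma)$.

Suppose $M\subset M'$, and that a function is given on $M'\smallsetminus M$ which extends Heegaard surfaces to Heegaard surfaces. We then get compatible \emph{gluing maps} on $\cH$ and $\cF$. If $M'\smallsetminus M$ is a collar, the gluing map on $\cF$ is an equivalence.

\medskip
Take $M=D^2\times[0,t]$, with $f_0$ the first coordinate of $D^2$, and let $t$ vary. Concatenation gives a map of monoids $j^1:\sH\to\sF$, where $\sF\simeq\Omega^3S^3$. The standard genus one element of $\sH$ is called a \emph{bubble}. Its punctured torus carries two \emph{meridians}, one bounding a disc on each side. We write $\Sigma_x$ for the result of inserting a bubble at a point $x\in\Sigma$.

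Every sutured manifold will have a \emph{base disc} in its boundary, meeting $\gamma$ in one arc, which all constructions avoid. We attach cylinders $D^2\times[0,t]$ at two places along this arc, and continue to call the result $M$. At the first place we attach bubbles. This defines the stabilization $\sigma$ and the telescopes $\cH_\infty(M)$ and $\cF_\infty(M)\simeq\cF(M)$. At the second place the monoids $\sH$ and $\sF$ act, commuting with $\sigma$. We write $H_*(Y,X)$ for the homology of the cone of a map $X\to Y$.

\begin{definition}
$N_*(M)=H_*\big(\cF_\infty(M)\hq\sF,\ \cH_\infty(M)\hq\sH\big)$, where $\hq$ denotes homotopy orbits.
\end{definition}

A gluing map that induces homology isomorphisms on $\cH_\infty$ and $\cF_\infty$ induces an isomorphism on $N_*$.

\medskip
We shall quote the following results.

\begin{enumerate}
\item[(T1)] \cite{Hat,Hat76,Gra,ES} For a handlebody $W$, the group $\Diff_\partial(W)$ is contractible, and so is any nonempty space of systems of disjoint discs with prescribed boundary. The concordance space of a compact orientable surface is contractible. For a surface with boundary, $\Diff_\partial$ and the spaces of systems of disjoint arcs with fixed ends have contractible components.

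\item[(T2)] \cite{MY} Suppose finitely many simple closed curves on the boundary of a handlebody each bound a disc. Then they can be spanned by embedded discs so that disjoint curves receive disjoint discs.

\item[(T3)] \cite{MS,Til} Let $E_\bullet\to B_\bullet$ be a levelwise fibration of semi-simplicial spaces whose face maps induce homology isomorphisms of fibers. Then the fiber over a vertex maps to the homotopy fiber of $\|E_\bullet\|\to\|B_\bullet\|$ by a homology isomorphism. For a homotopy commutative monoid $\mathsf M$ one has $H_*(\Omega B\mathsf M)=H_*(\mathsf M)[\pi_0^{-1}]$.

\item[(T4)] \cite[Theorem 6.2]{GRW} Let $X_0\to Y$ be a surjective fibration, with an open symmetric relation of adjacency between points of the same fiber. Let $X_p$ be the space of pairwise adjacent $(p+1)$-tuples. If any finitely many points of a fiber have a common neighbor, then $\|X_\bullet\|\to Y$ is a weak equivalence. The same follows for increasing tuples, if adjacent points are ordered by a locally constant label, since these form a retract.

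\item[(T5)] \cite[Theorem A.3.1]{Lur} Let $Y^\alpha\subset Y$ be a diagram of open subsets indexed by a poset. If for each $y$ the subposet of those $\alpha$ with $y\in Y^\alpha$ is contractible, then $\hocolim Y^\alpha\simeq Y$.
\end{enumerate}

\begin{proposition}\label{basic}
We have $\sH\simeq\coprod_g BG_g$ and $N_*(D^3)=0$. The monoid $\sH$ is homotopy commutative, and $B\sH\to B\sF$ is a map of $H$-spaces inducing an isomorphism on $\pi_1\cong\Z$.
\end{proposition}

\begin{proof}
By \cite{Wal}, the contractible group $\Diff_\partial(D^3)$ acts transitively on the surfaces of each genus. By (T1) the stabilizers have contractible components. This gives the first claim.

Both orbit spaces defining $N_*(D^3)$ are telescopes of contractible spaces. Juxtaposition in the second direction tangent to the flat surface makes $\sH\to\sF$ a map of $E_2$-algebras. Finally, the Gauss map of a bubble has degree $\pm1$, so the bubble generates $\pi_0\sF$.
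\end{proof}

\section{Three complexes of arcs}

In this section $M$ is full. Choose disjoint intervals $J_0,J_1\subset\gamma$ and parametrize them by $[0,1]$, one along the orientation of $\gamma$ and one against it. A strip in $\Sigma$ can then join them, matching the parameters. An arc has \emph{position} $t\in\mathbb Q\cap(0,1)$ if it joins the two points with parameter $t$.

\begin{definition}
The vertices of the following complexes are arcs in $\Sigma$ having a position, taken up to isotopy rel ends. The vertices of a simplex have distinct positions and disjoint representatives. The further conditions are these.
\begin{enumerate}
\item For $\cA(\Sigma)$, fix an arc $\ell\subset M$ from $J_0$ to $J_1$. Vertices are isotopic to $\ell$ in $M$, with ends sliding in $J_0$ and $J_1$. Simplices are primitive in both $U_-$ and $U_+$.
\item For $\cP(\Sigma)$, fix a band of parallel arcs $\eps_t\subset R_-$, with $\eps_t$ in position $t$. A vertex in position $t$ bounds a disc in $U_-$ together with $\eps_t$. Simplices are primitive in $U_+$.
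\item For $\cW(\Sigma)$, let $M=P\times[-1,1]$ for a connected surface $P$, with $\gamma=\partial P\times\{0\}$. Fix a band of parallel nonseparating arcs $\alpha_t\subset P$. Put $\Delta_t=\alpha_t\times[-1,1]$ and $\eps_t^\pm=\Delta_t\cap R_\pm$. A vertex in position $t$ bounds a disc in $U_-$ together with $\eps_t^-$, and a disc in $U_+$ together with $\eps_t^+$.
\end{enumerate}
\end{definition}

Let $K$ be one of these complexes. A finite subcomplex $L\subset K(\Sigma)$ is \emph{stably null} if it is null-homotopic in $K(\sigma^n\Sigma)$ for some $n$. For empty $L$ this means that $K(\sigma^n\Sigma)$ is nonempty. The section is devoted to the following result.

\begin{theorem}\label{contract}
Every finite subcomplex of $\cA(\Sigma)$, $\cP(\Sigma)$ or $\cW(\Sigma)$ is stably null.
\end{theorem}

For a finite nonempty set $T$ of positions, let $X_T\to\cH(M)$ be the covering space whose fiber is the set of simplices with positions $T$. Then $\hocolim_TX_T\to\cH(M)$ is a bundle with fiber $|K(\Sigma)|$. So the theorem gives an $\sH$-equivariant weak equivalence
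\begin{equation}\label{res}
\hocolim_T\,(X_T)_\infty\ \simeq\ \cH_\infty(M).
\end{equation}

We need two lemmas. The first is the familiar surgery argument for complexes of discs; compare \cite{HW}.

\begin{lemma}\label{discs}
Let $W$ be a handlebody, possibly with an open ball removed, and let $R\subset\partial W$ be a subsurface. Consider a complex whose vertices are embedded discs (not isotopy classes) and whose simplices are sets of disjoint discs. If it is nonempty, it is contractible in each of the following cases:
\begin{enumerate}
\item[(a)] the vertices are the discs meeting $R$ in exactly one member of a given family $\eps_t$ of parallel arcs or circles;
\item[(b)] the vertices are the nonseparating discs with boundary in $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a finite subcomplex, choose a vertex $E$ transverse to its discs. In case (a), choose $E$ in a new position. Each curve of intersection cuts off a subdisc of $E$; in case (a) we take the one missing $R$. Choose a minimal such subdisc $E'$, coming from the vertex $v$.

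Surger $v$ along $E'$. Keep the piece that meets $R$ in case (a), or a nonseparating piece in case (b), and push it off $v$. By minimality $E'$ misses all neighbors of $v$. So the new disc is adjacent to the whole star of $v$, and substituting it for $v$ is a homotopy. The number of intersections with $E$ has dropped, and eventually $E$ is a cone point.
\end{proof}

Say that an arc \emph{runs through} a bubble if it crosses the punctured torus once, along the following curve. For $\cP$ it is the meridian that bounds in $U_-$. For $\cA$ it is the sum of the two meridians. Diverting a vertex through a bubble gives another vertex, because the added arc is unknotted in the ball of the bubble. In these two complexes we have:
\begin{itemize}
\item[$(*)$] Let $s$ be a simplex of $K(\Sigma)$ missing $x$. Let $w\subset\Sigma_x$ be a vertex in a new position, disjoint from $s$ and running through the bubble. Then $s\cup\{w\}$ is a simplex.
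\end{itemize}
Indeed, on each relevant side a meridian disc of the bubble meets $w$ once and misses $s$. The dual discs of $s$ can be freed from $w$ by band sums along $w$ with copies of that disc.

The second lemma says that it does not matter where we stabilize. The move in its proof is the bubble move of \cite{FS}.

\begin{lemma}\label{anywhere}
Represent a finite subcomplex $L\subset K(\Sigma)$ by arcs in pairwise minimal position, and let $x\in\Sigma$ miss them. Then $L$ is stably null in $K(\Sigma)$ if and only if its image is stably null in $K(\Sigma_x)$.
\end{lemma}

\begin{proof}
This is clear when $x$ lies next to the base disc. Moving $x$ changes $\Sigma_x$ by an isotopy. So it suffices to show that $L\to K(\Sigma_x)$ changes by a homotopy when $x$ crosses one arc $v$ at a generic point.

Let $v$ have position $t$. Let $v_u$ and $v'_u$ be its parallel copies in position $u$ that pass on the two sides of the bubble. We arrange that the bubble is on the side of larger positions from $v_u$ and of smaller positions from $v'_u$. Choose $t_0<t<t_1<t_2$, all very close to $t$.

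For $\cA$ and $\cP$, let $w_u$ be the copy running through the bubble, and consider the sequence
$$v_t,\quad w_{t_1},\quad v'_{t_2},\quad w_{t_0},\quad v'_t .$$
Consecutive terms are disjoint. By $(*)$ they span a simplex together with any simplex in the link of $v$. So each substitution is a homotopy. For $\cW$, where parallel arcs are adjacent, use the sequence $v_t,\ v'_{t_2},\ v'_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{contract} for $\cA$]
A generic arc isotopic to $\ell$ misses the cores of the $1$-handles of $U_\pm$, so it can be pushed into a collar of $\Sigma$. It is then given by a diagram on $\Sigma$. We take the diagram in a new position and transverse to the arcs of $L$. By Lemma \ref{anywhere} we may insert bubbles at will.

At each self-crossing, insert a bubble and lead the upper strand over its tube. At each crossing with an arc $v$ of $L$, insert a bubble beside $v$ and replace $v$ by a parallel copy running through it. We have just seen that this is a homotopy of $L$. The copy does not separate the punctured torus, so the new arc can get to the other side inside the bubble, parallel to a meridian. Finally, let the new arc run through one more bubble.

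These changes preserve its isotopy class in $M$. It now lies on the surface and misses all arcs of $L$. By $(*)$ it is a cone point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{contract} for $\cP$]
By (T2), $L$ lifts to the complex of discs in $U_-$ that meet $R_-$ in some $\eps_t$. That complex contains the vertical discs $\eps_t\times I$, so it is contractible by Lemma \ref{discs}. Extend the lift to a simplicial map on a triangulated cone $C$ that contains $L$ as a full subcomplex.

Replace the disc at each vertex of $C\smallsetminus L$ by a parallel copy, using distinct new positions. Adjacent vertices of $C$ now have disjoint discs. Divert the boundary arc of each such copy through a bubble of its own, inserted away from all the other arcs. By $(*)$ this maps $C$ to the complex $\cP$ of the new surface. Now apply Lemma \ref{anywhere}.
\end{proof}

The case of $\cW$ is a stable and parametrized form of Haken's lemma \cite{Hak}. For the uniqueness question in Haken's lemma without stabilization, see \cite{FS2}. The first step below is the normalization procedure of Kneser and Haken.

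\begin{proof}[Proof of Theorem \ref{contract} for $\cW$]
Call a disc in $M$ with boundary $\partial\Delta_t$ a \emph{wall}. A wall is \emph{simple} if it meets $\Sigma$ transversally in a single arc. By (T2) the vertices of $L$ are represented by simple walls, adjacent ones being disjoint. By Lemma \ref{discs}, $L$ is null-homotopic in a finite complex $L'\supset L$ of walls, which we put in general position.

We shall modify $\Sigma$ and the walls of $L'$. Adjacent walls will stay disjoint, the walls of $L$ will stay simple, and the question whether $L$ is stably null will be unaffected. We claim that we can achieve the following:
\begin{quote}
every wall meets $U_+$ in discs, and every wall that previously met $U_-$ in discs is simple.
\end{quote}
Applying the claim, and then applying it again with the signs exchanged, makes all the walls simple. Then $L'$ maps to $\cW$, and the theorem follows.

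\emph{Step 1.} Cut $U_+$ into a ball by disjoint discs $E_i$. We take them to miss all the $\eps_t^+$ and to meet $R_+$ in at most one arc each. This is possible because $\alpha_t$ does not separate $P$. Identify $E_i$ with the unit square, so that the top edge lies in $\Sigma$ and contains in its interior the ends of all arcs of intersection with the walls.

For each wall $\Delta$, discard the circles of $\Delta\cap E_i$. Replace an arc with ends $a<b$ by the parabola $y=1-(x-a)(b-x)$, which we call a \emph{chord}. Disjoint arcs give disjoint chords. The chords of $\Delta$, together with $\Delta\cap\partial U_+$, form closed curves on the boundary of the ball. Span these curves by discs, for all walls at once, using (T2). Substitute the union of these discs for $\Delta\cap U_+$, and keep the component containing $\partial\Delta$.

Abstractly we have taken a planar subsurface of $\Delta$ and capped its inner boundary circles, so the result is again a wall. Its components in $U_-$ are among the old ones, and the arcs of $L$ have not changed. Each component of $\Delta\cap U_+$ is now cut into discs by its chords. We may therefore \emph{select}, in each component, a set of chords joining its boundary circles as a tree. Cutting along the selected chords turns the component into a disc. No chord of a simple wall is selected.

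\emph{Step 2.} Thicken $E_i$ to $E_i\times[-\delta,\delta]$, in which the walls are products. A region $G\subset E_i$ hanging from the top edge determines a new surface, by transferring $G\times[-\delta,\delta]$ from $U_+$ to $U_-$. Begin with a thin rectangle whose top side contains the ends of all chords. Lower its bottom side until it has passed every chord. This is an isotopy of $\Sigma$.

We interrupt the isotopy just before it passes the lowest point of each unselected chord $\kappa$. At that moment we add to $G$ a small thickened arc, with both ends on the bottom side, passing below this point. A small hole containing the point is thus left behind. By general position the arc and the hole meet no other chord.

At the end, each selected chord lies in $G$. At all times, each unselected chord meets the complement of $G$ in one interval. So $\Delta\cap U_+$ has been cut along the selected chords and otherwise changed by an isotopy, and it is now a union of discs. The walls of $L$ have been simple throughout. If $\Delta\cap U_-$ was a union of discs, then $\Delta\cap U_+$ was connected, and $\Delta$ is now simple.

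It remains to examine an interruption. The new tube, together with the hole, forms a bubble. It meets only the wall $\Delta$ containing $\kappa$. If $\Delta$ is not in $L$, Lemma \ref{anywhere} applies. If it is, take a parallel copy of $\Delta$ on the lower side of $\kappa$, and push this copy down so that it passes below the small arc. The copy is simple both before and after the tube is added. It is disjoint from $\Delta$, from the neighbors of $\Delta$, and from the bubble. Substituting it for $\Delta$ is a homotopy of $L$ on both surfaces, and Lemma \ref{anywhere} applies again.
\end{proof}

\section{Changing the sutures}

Let $\delta$ be an arc in $R_+$ or $R_-$ with ends on $\gamma$. The \emph{band move} along $\delta$ attaches a collar to $M$ containing the trace of surgery on $\gamma$ along $\delta$. Relative to the new boundary, one compression body gains a $1$-handle and the other keeps the handles it had. So this is a gluing map. A \emph{capping} attaches a collar in which a suture that bounds a disc of $R_\pm$ is closed off. Provided that sutures remain, this is a gluing map as well.

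The analogue of Harer stability is the following.

\begin{theorem}\label{harer}
\begin{enumerate}
\item For a full sutured manifold, every band move induces a homology isomorphism on $\cH_\infty$.
\item Give $S^2\times I$ one suture on each boundary sphere, with the base disc on the outer sphere. Then capping the inner suture, on either side, induces a homology isomorphism on $\cH_\infty$.
\end{enumerate}
\end{theorem}

As in \cite{GRW2}, we work only in the colimit and argue by induction on the homological degree. We first remove the dependence on the place of stabilization.

\begin{lemma}\label{place}
Let $M$ be full. Attaching a bubble at any point $p\in\gamma$ induces a homology isomorphism $\sigma_p$ of $\cH_\infty(M)$.
\end{lemma}

\begin{proof}
Use \eqref{res} for $\cA$, with the base disc next to the end $0$ of $J_0$ and $p$ next to the end $0$ of $J_1$. The map $\sigma_p$ acts on the diagram $X_T$. On $X_T$ we can slide the bubble from $p$ to the base disc, alongside the arc of smallest position. So $\sigma_p\simeq\sigma$ on $X_T$. Hence $\sigma_p$ is a homology isomorphism on each $(X_T)_\infty$, and therefore on their homotopy colimit.
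\end{proof}

\begin{proof}[Proof of Theorem \ref{harer}, part 1]
Assume that all band moves are isomorphisms on $H_q$ for $q<k$. Let $b$ be a band move with target $(M,\gamma)$. By symmetry we may suppose that its band is added to $R_-$. Let $\eps_t$ be the parallel cocores of that band, and form the complex $\cP$. Let $\gamma_T$ be the sutures obtained by cutting $R_-$ along the $\eps_t$ with $t\in T$.

We claim that $X_T\simeq\cH(M,\gamma_T)$. By (T1), choosing actual arcs and their discs in $U_-$ does not change the homotopy type of $X_T$. The space of such systems of half-discs in $M$ is contractible, since they shrink to the boundary. So we may fix them and remove their neighborhoods. What remains of $\Sigma$ is a Heegaard surface for $\gamma_T$ exactly when the arcs are primitive in $U_+$. This proves the claim. Under this identification each map $X_{\{t\}}\to\cH(M,\gamma)$ is $b$, up to isotopy, and the face maps are band moves.

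In the spectral sequence of \eqref{res}, the rows $q<k$ are therefore chain complexes of a simplex with constant coefficients. It follows that
\begin{equation}\label{colim}
H_k(\cH_\infty(M,\gamma))=\varinjlim_T H_k(\cH_\infty(M,\gamma_T)).
\end{equation}
In particular every band move is onto on $H_k$.

Let $\mu$ be a band move along a boundary parallel arc, so that it splits off a small circle. Capping that circle is a left inverse of $\mu$. So $\mu$ is an isomorphism on $H_k$. Let $m$ be the dual band move, which joins the small circle on again. The composite $m\mu$ adds a tube along a boundary parallel arc, so it is some $\sigma_p$. By Lemma \ref{place}, $m$ is also an isomorphism on $H_k$.

Between consecutive arcs $\eps_t$ lies a small disc of $R_-$. Thus every face map $X_T\to X_{T\smallsetminus t}$, with $|T|\ge2$, has the form $m$. The diagram in \eqref{colim} consists of isomorphisms, and so $b$ is an isomorphism on $H_k$.
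\end{proof}

For part 2 we need one more contractibility statement. Let $W$ be a handlebody with an open ball removed, and let $S$ be the resulting sphere. Let $P$ be the complement of finitely many disjoint discs in the other boundary component. A system of disjoint arcs from $S$ to $P$ is \emph{vertical} if its exterior is a compression body on what remains of $S$. Let $V_p(W)$ be the space of ordered vertical systems of $p+1$ arcs.

\begin{lemma}\label{vertical}
The space $\|V_\bullet(W)\|$ is weakly contractible.
\end{lemma}

\begin{proof}
We use induction on the genus. In genus zero $W=S^2\times I$. The concordances of $S^2$ act transitively on the vertical systems with given ends in $P$. A stabilizer is equivalent to the concordance space of a planar surface. By (T1), $V_p(W)$ is therefore equivalent to the ordered configuration space $\Conf_{p+1}(P)$. Now apply (T4).

In positive genus, let $\mathcal N$ be the complex of nonseparating discs in $W$ with boundary in $P$. For a simplex $\alpha$, let $V_p^\alpha$ be the open set of systems disjoint from it. These are the vertical systems in the piece of $W\smallsetminus\alpha$ containing $S$, which has smaller genus. So $\|V^\alpha_\bullet\|\simeq*$.

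The discs disjoint from a given vertical system form a nonempty complex, by the definition of verticality. It is contractible by Lemma \ref{discs}, applied to the exterior of the system. By (T5) and Lemma \ref{discs},
$$\|V_\bullet(W)\|\simeq\hocolim_\alpha\|V_\bullet^\alpha\|\simeq|\mathcal N|\simeq*.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{harer}, part 2]
Suppose that after capping the inner sphere $S$ lies in $R_-$, and write $\cH$ for the target. Let $Y_p$ be the space of $\Sigma\in\cH$ together with a vertical system of $p+1$ arcs in $U_-$ from $S$ to $\Sigma$. By Lemma \ref{vertical}, $\|Y_\bullet\|\simeq\cH$.

The initial points of the arcs define a fibration $Y_p\to\Conf_{p+1}(S)$. Arcs with a fixed initial point and a free end form a contractible space. Drilling them out identifies the fiber with the space of Heegaard surfaces for $p+1$ small sutures on $S$. On fibers, the face maps cap one of at least two such circles. Each is a left inverse of a band move, and so is a homology isomorphism after stabilization.

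The base $\|\Conf_\bullet(S)\|$ is contractible by (T4). By (T3) the stabilized fiber over a vertex maps to $\cH_\infty$ by a homology isomorphism. This map is the capping.
\end{proof}

\begin{corollary}\label{puncture}
With one suture on each boundary sphere, $N_*(S^2\times I)=0$.
\end{corollary}

\begin{proof}
Fix an interior point $x\in D^3$. Let $\cH^0$ and $\cH^\pm$ be the subspaces of $\cH(D^3)$ where $f(x)=0$ and where $\pm f(x)\ge0$. Adding small multiples of a bump function gives $\cH^0$ a bicollar. So $\cH(D^3)$ is the homotopy pushout of $\cH^-\leftarrow\cH^0\to\cH^+$, and the same holds for $\cF(D^3)$. Write $N^0_*$ and $N^\pm_*$ for the corresponding relative groups. Since $N_*(D^3)=0$, the Mayer--Vietoris sequence shows that
\begin{equation}\label{mv}
N^0_*\longrightarrow N^-_*\oplus N^+_*
\end{equation}
is an isomorphism.

The direction of $df_x$ fibers $\cH^0$ over $S^2$. Removing a small ball around $x$ identifies the fiber with $\cH(S^2\times I)$, and its maps to $\cH^\pm$ with the two cappings. The same is true for $\cF$.

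Suppose that $j$ is least with $N_j(S^2\times I)\ne0$. The Serre spectral sequence identifies $N^0_j$ with this group. By Theorem \ref{harer}, both components of \eqref{mv} are isomorphisms in degree $j$. Then \eqref{mv} is not onto, a contradiction.
\end{proof}

\section{The homology type of the monoid $\sH$}

The goal of this section is the following result.

\begin{theorem}\label{ball}
The map $B\sH\to B\sF$ is a weak equivalence, and $N_*(M)=0$ for every full sutured manifold $M$.
\end{theorem}

We argue by induction. Let $r\ge2$, assume that $H_j(B\sF,B\sH)=0$ for $j<r$, and put
$$\Lambda=H_r(B\sF,B\sH).$$
The assumption holds for $r=2$ by Proposition \ref{basic}. We must show that $\Lambda=0$. The idea is to carry an element of $\Lambda$ around a loop in $M$ and to detect it by its flux through a disc. This resembles the Bass--Heller--Swan splitting in algebraic $K$-theory.

\medskip
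The edges of the bar construction define a suspension homomorphism
$$e:H_{r-1}(\sF,\sH)\longrightarrow\Lambda .$$
It is onto, for the following reason. Since $B\sH\to B\sF$ is a map of $H$-spaces, it is $(r-1)$-connected and $\Lambda$ is generated by spherical classes. These are suspensions of classes in $H_{r-1}(\Omega B\sF,\Omega B\sH)$. By (T3) every such class has the form $\sigma^{-n}x$ with $x\in H_{r-1}(\sF,\sH)$. Translating a relative class by a fixed loop does not change its suspension.

Let $\Sigma\in\cH(M)$, and let $T^1\Sigma$ be its unit tangent bundle. A unit vector determines a small cube crossed by $\Sigma$, into which we may insert an element of $\sH$ or $\sF$. This gives a map of pairs
$$T^1\Sigma\times(\sF,\sH)\longrightarrow(\cF(M),\cH(M)).$$
For $c\in H_1(T^1\Sigma)$ and $x\in H_{r-1}(\sF,\sH)$, let $\langle c,x\rangle\in N_r(M)$ be the image of $c\times x$. These classes are bilinear, natural under gluing maps, and invariant under isotopy of $\Sigma$. They are also unchanged by stabilizing $\Sigma$, because $\sigma$ is homotopic to the action of an element of $\sH$. Write $[c]$ for the image of $c$ in $H_1(M)$.

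\begin{proposition}\label{flux}
Let $M$ be a full sutured manifold.
\begin{enumerate}
\item $N_j(M)=0$ for $j<r$.
\item $N_r(M)$ is generated by the classes $\langle c,x\rangle$.
\item There is a homomorphism $\theta:N_r(M)\to H_1(M)\otimes\Lambda$ with $\theta\langle c,x\rangle=[c]\otimes e(x)$ for all $\Sigma$, $c$ and $x$.
\end{enumerate}
\end{proposition}

Wherever parts 2 and 3 hold, $\theta$ is unique and onto. It is then natural under gluing maps and diffeomorphisms.

\begin{proof}[Proof for handlebodies]
Any two systems of sutures on a connected boundary are related by band moves and isotopies. Indeed, we can cut $R_-$ into discs and then join these into one disc, and each band move has a dual that reverses its effect on the sutures. By Theorem \ref{harer} we may therefore assume that $M=P\times[-1,1]$, where $P$ is a disc with $g$ holes. Choose $g$ disjoint bands of arcs joining the holes to the outer boundary.

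Consider one band, with its discs $\Delta_t$. Let $\cH_T$ and $\cF_T$ be the subspaces of functions and sections that are standard near the $\Delta_t$ with $t\in T$. Here standard means given by the height function.

By (T1), a simplex of $\cW(\Sigma)$ determines its walls up to contractible choice, and the space of systems of walls in $M$ is contractible. Hence $\cH_T\simeq X_T$. By \eqref{res}, $\hocolim_T(\cH_T)_\infty\simeq\cH_\infty(M)$.

Also $\hocolim_T\cF_T\simeq\cF(M)$. The homotopy fiber of this map is the join, over all $t$, of the spaces of homotopies from a given section on $\Delta_t$ to the standard one. Each of these spaces is nonempty because $\pi_2S^3=0$, so the infinite join is contractible.

Cutting along the discs gives Heegaard surfaces in all the pieces. They are connected because $R_\pm$ is connected in each piece. Thus for $|T|=p+1$,
$$\cH_T\simeq\cH(M')\times\sH^p,$$
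where $M'$ is the outer piece and the other factors are the slabs between consecutive discs. The projection to the slabs commutes with the face maps of the bar construction. Indexing that construction by chains of positions does not change its realization \cite{Seg}.

Now resolve $\cH(M')$ using the next band, and continue. After $g$ steps the outer piece is a ball, whose homotopy orbit space is contractible. The same applies to $\cF$. The slabs therefore give an isomorphism
$$N_*(M)\cong H_*\big((B\sF)^g,(B\sH)^g\big).$$
This proves part 1. It also gives an isomorphism $\theta:N_r(M)\cong\Lambda^g=H_1(M)\otimes\Lambda$, whose $i$th component is defined by the $i$th band.

It remains to compute $\theta\langle c,x\rangle$. After stabilization and isotopy, $\Sigma$ is standard on a slab between two discs $\Delta_t$ and $\Delta_{t'}$ of each band. Represent $c$ by a loop that crosses these slabs straight, with the standard frame. We lift the resulting family to the homotopy colimit, using the disc $\Delta_t$ while the cube is away from the slab.

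To carry the cube across, first change from $\Delta_t$ to $\Delta_{t'}$ while the slab is empty. Then move the cube into the slab, change back to $\Delta_t$, and move the cube out through $\Delta_{t'}$. In the bar construction the first change is the unit edge, and the second is the edge labeled by the contents of the cube. So each crossing contributes $\pm e(x)$, according to its direction, with one overall sign that we absorb into $\theta$. This proves part 3. Part 2 follows, since $e$ and $H_1(T^1\Sigma)\to H_1(M)$ are onto.
\end{proof}

To reach other manifolds we drill out arcs. Fix $\ell$ as in the definition of $\cA$. Let $\cT_p$ be the space of systems $\tau$ of $p+1$ disjoint arcs in $M$, each isotopic to $\ell$, with increasing positions. We equip the arcs with a nowhere zero conormal field that equals $df_0$ near the ends. The exterior $M_\tau$ is a full sutured manifold, whose new sutures run along the arcs as this field prescribes.

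The groups $N_j(M_\tau)$ form local systems on the spaces $\cT_p$, compatible with the face maps. We write $H_s(\cT_\bullet;-)$ for the homology of the semi-simplicial space with such coefficients. In particular, $H_0$ is the quotient of the sum of the vertex groups by monodromy and by the edges.

\begin{lemma}\label{ss}
There are first quadrant spectral sequences
$$H_s(\cT_\bullet;N_j(M_\tau))\Rightarrow N_{s+j}(M),\qquad
H_s(\cT_\bullet;\widetilde H_j(M_\tau;\Lambda))\Rightarrow\widetilde H_{s+j}(M;\Lambda).$$
\end{lemma}

\begin{proof}
Use \eqref{res} for $\cA$. By (T1) we may include actual arcs in $X_T$. Recording these arcs, with the field $df$, defines a fibration over $\cT_\bullet$. The arcs are primitive on both sides exactly when the rest of $\Sigma$ is a Heegaard surface in $M_\tau$. So the fiber is equivalent to $\cH(M_\tau)$.

On the other side, consider pairs $(s,\tau)$, where $s\in\cF(M)$ comes with a homotopy along $\tau$, rel ends, to the given conormal field. These fiber over $\cT_\bullet$ with fiber equivalent to $\cF(M_\tau)$. Given finitely many arcs, a generic further arc misses them. It admits the required homotopy because $S^3$ is simply connected. By (T4) these spaces resolve $\cF(M)$.

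The two resolutions are compatible with $j^1$, with stabilization and with the monoid actions. This gives the first spectral sequence. By (T4) again, $\|\cT_\bullet\|\simeq*$, and the pairs $(\tau,y)$ with $y\in M\smallsetminus\tau$ resolve the interior of $M$. This gives the second.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flux} in general]
Let the \emph{complexity} of $M$ be the least number of disjoint proper arcs whose exterior is a handlebody. It is finite, as one sees from the $1$-handles of a decomposition relative to $\partial M$. If it is positive, let $\ell$ be one arc of a minimal system, with its ends slid to $\gamma$. Then $M_\tau$ has smaller complexity for every vertex $\tau$.

Part 1 follows from Lemma \ref{ss} by induction on $j$ and, for fixed $j$, on the complexity. If the rows below $j$ vanish, then $N_j(M)=H_0(\cT_\bullet;N_j)$, and this is a quotient of a sum of vertex groups. In the same way $N_r(M)=H_0(\cT_\bullet;N_r)$, and part 2 follows for all $M$.

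For part 3, use induction on the complexity again. On a vertex group define $\theta$ as the composite
$$N_r(M_\tau)\to H_1(M_\tau)\otimes\Lambda\to H_1(M)\otimes\Lambda .$$
This is invariant under monodromy. By part 2 the edge groups are generated by classes $\langle c,x\rangle$, and both faces of an edge send such a class to $[c]\otimes e(x)$. So $\theta$ is defined on $N_r(M)$. It satisfies the formula whenever $c$ lies in the complement of a vertex of $\cA(\Sigma)$.

Now take any $\Sigma$. After stabilization it carries a vertex $a$ of $\cA$ that runs through a bubble. Then $H_1(T^1\Sigma)$ is generated by loops in the complement of $a$, together with one loop $d$ in that bubble. Move the bubble to the base disc. This shows that $\langle d,x\rangle$ comes from $N_r(D^3)=0$. Since also $[d]=0$, the formula holds for all $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ball}]
Take $M=S^2\times I$ as in Corollary \ref{puncture}, and let $\ell$ be a vertical arc. For every vertex $\tau$ the exterior $M_\tau$ is a ball, so $N_*(M_\tau)=0$ and $\widetilde H_*(M_\tau)=0$.

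In the first spectral sequence of Lemma \ref{ss}, the rows below $r$ vanish. Hence $H_1(\cT_\bullet;N_r)$ is a quotient of $N_{r+1}(M)$, which is zero by Corollary \ref{puncture}.

The natural map $\theta$ is onto. Its kernel vanishes at the vertices, so the group $H_0$ with coefficients in this kernel is zero. The long exact sequence now gives
$$H_1\big(\cT_\bullet;H_1(M_\tau)\otimes\Lambda\big)=0 .$$
In the second spectral sequence the bottom row and the column $s=0$ both vanish. The displayed group is therefore $H_2(S^2\times I;\Lambda)=\Lambda$. Thus $\Lambda=0$.

By induction on $r$, the map $B\sH\to B\sF$ is a homology equivalence of $H$-spaces, and so it is a weak equivalence. Part 1 of Proposition \ref{flux} now holds for every $r$, which gives $N_*(M)=0$.
\end{proof}

Since $B\sF\simeq\Omega^2S^3$, this proves part 1 of Theorem \ref{main}. Part 2 follows from (T3) and Proposition \ref{basic}.

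\begin{proof}[Proof of Corollary \ref{cor}]
The homotopy groups of $\Omega^3_0S^3$ are finite. By Serre's theorem their first $p$-torsion is $\Z/p$, in degree $2p-3$. The Hurewicz theorem modulo torsion prime to $p$ gives the same statement for homology. The map $\Omega^3_0S^3\to Q_0S^0$ is an isomorphism on $\pi_1$ and $\pi_2$, and so on $H_1$ and $H_2$. By the Barratt--Priddy--Quillen theorem these are the first two homology groups of the infinite symmetric group, and both are $\Z/2$.
\end{proof}

\section{Using other $3$-manifolds}

One more application of group completion passes from the ball to an arbitrary full sutured manifold $M$.

\begin{proof}[Proof of Theorem \ref{main}, part 3]
Every element of $\sH$ is isotopic to a row of bubbles, so it acts on $\cH_\infty(M)$ by a homology isomorphism. By (T3), the space $\cH_\infty(M)$ has the homology of the homotopy fiber of
$$\cH_\infty(M)\hq\sH\longrightarrow B\sH .$$
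The same holds for $\cF_\infty(M)$ and $\sF$. The two bases are equivalent by Theorem \ref{ball}, so there is a relative Serre spectral sequence
$$H_s\big(B\sF;H_q(\cF_\infty(M),\cH_\infty(M))\big)\Rightarrow N_{s+q}(M)=0 .$$

Suppose that $q$ is least with $H_q(\cF_\infty(M),\cH_\infty(M))\ne0$. Then the coinvariants of this group under $\pi_1B\sF=\Z$ vanish. The group is a direct sum over the components of $\cF(M)$. By Hopf's theorem these components are classified by the degree, which a bubble changes by one. So $\Z$ permutes the summands freely and transitively, and the coinvariants are isomorphic to each summand. This is a contradiction.
\end{proof}

The theorem also computes the stable homology of the Goeritz groups of $M$. Let $G(M,\Sigma)$ be the group of components of the group of diffeomorphisms that fix $\partial M$ and preserve $\Sigma$. Let $\cF_\Sigma(M)$ be the component of $\cF(M)$ containing the $1$-jet of $\Sigma$.

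\begin{corollary}
For every Heegaard surface $\Sigma$ in a full sutured manifold $M$,
$$\varinjlim_n H_*\big(G(M,\sigma^n\Sigma)\big)\cong H_*\big(\cF_\Sigma(M)\hq\Diff_\partial(M)\big).$$
\end{corollary}

\begin{proof}
The maps $j^1$ and $\sigma$ are equivariant for $\Diff_\partial(M)$, which preserves the genus and hence the degree. So the homology equivalence of Theorem \ref{main} passes to homotopy orbits, one component at a time. The orbits of $\Diff_\partial(M)$ in $\cH(M)$ are open by isotopy extension, and the stabilizers have contractible components by (T1). Thus $\cH(M)\hq\Diff_\partial(M)$ is the disjoint union of the spaces $BG(M,\Sigma')$. The component of its telescope that contains $\Sigma$ is $\hocolim_nBG(M,\sigma^n\Sigma)$.
\end{proof}

\end{document}
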